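\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{\mathbb I}
\newcommand{\UU}{\mathcal U}
\newcommand{\II}{\mathcal I}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\SL}{{\rm SL}(2)}
\newcommand{\SO}{{\rm SO}(2)}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\title[The regularity threshold for martensitic microstructures]{The regularity threshold for\\ planar martensitic microstructures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{74N15, 35R70, 49J45}
\keywords{Two-well problem, Convex integration, Rigidity and flexibility, Eulerian-Lagrangian description, Energy scaling.}

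\begin{document}
\begin{abstract}
We study planar deformations whose gradient lies in finitely many frame-indifferent wells of equal determinant. For every affine boundary datum in the relative interior of the quasiconvex hull, we construct a solution whose gradient belongs to $W^{s,p}$ for all $sp<1$. This range is optimal. For two wells it closes the gap, on the fractional Sobolev scale, between convex integration and the rigidity theorem of Dolzmann and M\"uller. It also shows that the minimal energy with a surface term of weight $\eps$ is of order $\eps^{1-o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

In the nonlinear theory of martensite \cite{BJ,Bh}, a deformation $y$ of a domain $\Omega\subset\R^2$ has zero elastic energy when its gradient lies in a union of wells $K=\SO U_1\cup\dots\cup\SO U_m$. The variants $U_i$ are related by crystal symmetry, so they have the same determinant. A basic question is which solutions there are to
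\begin{equation}\label{problem}
\nabla y\in K\quad\text{a.e. in }\Omega,\qquad y(x)=Fx\quad\text{on }\partial\Omega .
\end{equation}

For two wells the answer depends on regularity. Dolzmann and M\"uller \cite{DM} proved that a map with $\nabla y\in K$ is locally a laminate if its phases have finite perimeter. M\"uller and \v Sver\'ak \cite{MS} used convex integration to obtain Lipschitz solutions of \eqref{problem} for every $F$ in the relative interior of the quasiconvex hull $K^{\rm qc}$; see \cite{DaM} for the Baire category method. These solutions are not locally laminates.

\textbf{Exact solutions}.
The problem of locating the transition between these two regimes was taken up by R\"uland, Zillinger, and Zwicknagl \cite{RZZ1,RZZ2}, see also \cite{RTZ}. For several model inclusions they built solutions with $\nabla y\in W^{s,p}$ for $sp$ below some positive exponent. Della Porta and R\"uland \cite{DPR} then treated the nonlinear two-well problem with equal determinants, reaching a range $sp<\theta_0$ with $\theta_0\in(0,1)$. Their exponent comes from interpolating between exponential convergence in $L^1$ and exponential growth in $BV$. To our knowledge, neither rigidity nor flexibility was known for $\theta_0\le sp<1$. For special families of more than two wells and special data there are solutions with finite perimeter \cite{CKZ}.

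We prove that flexibility holds in the whole range $sp<1$, for any finite number of wells with equal determinant and all interior data. A single solution serves for all exponents.

\textbf{Singularly perturbed model}.
A related question concerns the infimum of
\begin{equation}\label{energy}
\FF_\eps(y)=\int_\Omega\dist^2(\nabla y,K)\,dx+\eps\,|D\nabla y|(\Omega)
\end{equation}
under the boundary condition in \eqref{problem}. When $F$ is the average of a simple twin, the branching construction of Kohn and M\"uller \cite{KM} leads to the exponent $2/3$. Chan and Conti \cite{CC} established this scaling in the frame-indifferent setting, and \cite{CM} treats general domains in linear elasticity. Generic data call for laminates of second order, and we are not aware of matching bounds for them in the nonlinear problem. We show that the exponent is then $1$. The connection between such exponents and the regularity of exact solutions was pointed out in \cite{RTZ}.

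\textbf{Eulerian cut-off}.
We fill almost all of the domain with exact twins, which are never modified again, and leave unfinished only layers of arbitrarily small thickness. The difficulty is to keep the gradient in these layers strictly inside $K^{\rm qc}$.

Our point of view resembles that of Grandi, Kru\v z\'ik, Mainini, and Stefanelli \cite{GKMS}. They measure interfaces in the deformed configuration, prescribe the phase field there, and pull it back through the unknown deformation. In our problem the deformed length of an interface is the obstruction. A variant $U$ can border unfinished material along a direction $\tau$ only if $|U\tau|<\max_i|U_i\tau|$. With two wells, no direction has this property for both variants. Hence a twinned region cannot end on a straight line of the reference configuration.

We therefore prescribe the cut-off in a configuration whose coordinates are affine combinations of the Lagrangian and the Eulerian ones. A straight line there pulls back to a zigzag that follows the twin, and both of its slopes can be made admissible. The resulting pattern resembles a crossing twin \cite{Bh}. The proofs of our theorems do not depend on the results of \cite{GKMS}. Incompressibility is enforced by the classical device of a generating function, combined with the splines of Powell and Sabin \cite{PS}. This takes the place of the area-preserving building blocks of \cite{CT,MS}.

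\subsection*{Plan of the paper}
Section~\ref{sec:main} contains the statements, and Section~\ref{sec:basic} some elementary tools. The admissible directions of interfaces are found in Section~\ref{sec:exit}. Section~\ref{sec:layer} constructs the transition layer, and Section~\ref{sec:gen} assembles one step of the iteration. The theorems are proved in Section~\ref{sec:proofs}.

\section{Main results}\label{sec:main}

Throughout, $\Omega\subset\R^2$ is a bounded connected Lipschitz domain.

\subsection{Wells and boundary data}
After a dilation, the common determinant is $1$. We thus assume that
\[
K=\bigcup_{i=1}^m\SO U_i\subset\SL,\qquad m\ge2,
\]
and that the wells are distinct. On $\R^{2\times2}$ consider the norm
\[
N(F)=N_K(F):=\max_{e\ne0}\frac{|Fe|}{\max_i|U_ie|},
\]
which satisfies $N(RF)=N(F)$ for $R\in\SO$. Set
\[
\UU:=\{F\in\SL: N(F)<1\},\qquad \UU_\eta:=\{F\in\SL:N(F)\le1-\eta\}.
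\]
Bhattacharya and Dolzmann \cite{BD} showed that $K^{\rm qc}=\{F\in\SL:N(F)\le1\}$. Thus $\UU$ is the interior of $K^{\rm qc}$ relative to $\SL$. It is nonempty by Proposition~\ref{segments} below.

\subsection{Admissible states}
A \emph{piecewise affine map} is a Lipschitz map $y$ together with a countable family of disjoint open sets, its \emph{cells}, which cover the domain up to a null set and on each of which $y$ is affine. For $x$ in a cell, $\varrho_y(x)$ is the distance from $x$ to the boundary of that cell. For $\theta\in(0,1)$ and a set $\mathcal A$ of matrices we put
\[
\II_\theta(y;\mathcal A):=\int_{\{\nabla y\in\mathcal A\}}\varrho_y^{-\theta}\,dx,\qquad \II_\theta(y):=\II_\theta(y;\R^{2\times2}).
\]
We write $\mathcal A^c$ for the complement of $\mathcal A$.

A map is \emph{locally a laminate} if every point has a neighborhood in which its gradient takes at most two values and depends on only one linear coordinate.

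\subsection{Statement of the main results}

\begin{theorem}[Regularity threshold]\label{th1}
Let $F\in\UU$. Then \eqref{problem} has a piecewise affine solution $y$ with $\II_\theta(y)<\infty$ for every $\theta\in(0,1)$. In particular,
\[
\nabla y\in W^{s,p}(\Omega;\R^{2\times2})\quad\text{for all } s\in(0,1),\ p\in[1,\infty)\text{ with }sp<1 .
\]
Moreover:
\begin{itemize}
\item[i)] if $F\notin K$ and $sp\ge1$, no solution of \eqref{problem} has its gradient in $W^{s,p}$;
\item[ii)] if $m=2$, no solution of \eqref{problem} is locally a laminate, and none has phases of locally finite perimeter.
\end{itemize}
\end{theorem}

The existence statement is the new part. Assertions i) and ii) follow from known results and show that it is sharp.

\begin{theorem}[Scaling exponent]\label{th2}
Let $F\in\UU\setminus K$. Let $e(\eps)$ be the infimum of \eqref{energy} over all $y\in W^{1,2}(\Omega;\R^2)$ with $\nabla y\in BV$ and $y=Fx$ on $\partial\Omega$. There are positive constants $c$ and $C_\theta$, independent of $\eps$, such that
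\[
c\,\eps\le e(\eps)\le C_\theta\,\eps^\theta\qquad\text{for all }\eps,\theta\in(0,1).
\]
Hence $\log e(\eps)/\log\eps\to1$ as $\eps\to0$.
\end{theorem}

\begin{remark}[Higher dimensions]
Two distinct rank-one connected wells of equal positive determinant in $\R^{n\times n}$ can be brought to the form ${\rm SO}(n)\cup{\rm SO}(n)(\Id+\gamma e_1\otimes e_2)$. If $y$ is the planar solution of Theorem~\ref{th1}, then $(y(x_1,x_2),x_3,\dots,x_n)$ has its gradient in these wells, has the same regularity, and is not locally a laminate. So, for such wells, the theorem of \cite{DM} extends to no space $W^{s,p}$ with $sp<1$, in any dimension.
\end{remark}

\begin{remark}[Scope]
Wells with different determinants are not treated here. We also do not determine the subpolynomial factor in $e(\eps)$.
\end{remark}

\section{Properties of admissible deformations}\label{sec:basic}

In Sections~\ref{sec:basic}--\ref{sec:gen}, the positive constants $c,C$ depend only on $K$ unless stated otherwise, and $C_\theta$ may also depend on $\theta$. Let
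\[
J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad Z(n):=Jn\otimes n\quad(n\in\R^2).
\]
Then $Z(n)^2=0$ and $Z(e_2)=e_1\otimes e_2$. A \emph{shear segment} with normal $\nu\ne0$ is a family
\[
F_\alpha=F(\Id+\alpha Z(\nu)),\qquad\alpha\in I,
\]
where $F\in\SL$ and $I$ is a compact interval containing $0$. By rescaling $\alpha$ we can always make $\nu$ a unit vector.

For $K'\subset\SL$, set $K'^{(0)}:=K'$, and let $K'^{(j+1)}$ be the union of all shear segments, possibly degenerate, with endpoints in $K'^{(j)}$. The next fact is from \cite{BD}; we include its short proof.

\begin{lemma}[Lamination]\label{lamination}
Let $K'=\bigcup_i\SO U_i'\subset\SL$ be a finite union of wells. If $F\in\SL$ and $N_{K'}(F)\le1$, then $F\in K'^{(2)}$.
\end{lemma}

\begin{proof}
Every shear line through $F$ is unbounded in both directions. It therefore suffices to show that $N_{K'}(F)=1$ implies $F\in K'^{(1)}$. Choose a unit vector $e=J\nu$ with $|Fe|=\max_i|U_i'e|$. For each $i$ attaining the maximum there is a rotation $R_i$ with $R_iU_i'e=Fe$. As the determinants agree, $R_iU_i'=F(\Id+a_iZ(\nu))$ for some $a_i\in\R$. Hence
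\[
|U_i'(e+t\nu)|^2=|F(e+t\nu)|^2+2ta_i|Fe|^2+O(t^2).
\]
If these $a_i$ were all positive, or all negative, a small $t$ of the opposite sign would give $N_{K'}(F)>1$. So $a_i\le0\le a_j$ for some $i,j$.
\end{proof}

The layer-cake formula gives, for any measurable $\varrho>0$ on a set $E$,
\begin{equation}\label{cake}
|\{\varrho<r\}|\le M\min\{r,\delta\}\ \ \forall r>0\quad\Longrightarrow\quad\int_E\varrho^{-\theta}\,dx\le\frac{M\delta^{1-\theta}}{1-\theta}.
\end{equation}
This applies with $M=C$ if $\delta\le1$, $|E|\le C\delta$, and $\varrho$ is the distance from the boundary of a convex set of bounded diameter.

A \emph{model} for $G\in\SL$ is a piecewise affine map $v$ on an open rhombus $\Pi$ of diameter $1$, with $N(\nabla v)\le1$ a.e.\ and $v=Gx$ on $\partial\Pi$. The angles of all rhombi used below are bounded from below in terms of $K$.

\begin{lemma}[Substitution]\label{subst}
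Let $y$ be piecewise affine on a bounded open set, and let a model $v_G$ be given for every $G$ in a set $\mathcal B$. One can modify $y$ inside the cells with gradient in $\mathcal B$, keeping its values on their boundaries, so that the new map $\tilde y$ is piecewise affine, its new gradients are gradients of the models, and
\[
\II_\theta(\tilde y;\mathcal A)\le\II_\theta(y;\mathcal A\setminus\mathcal B)+C\,\II_\theta(y;\mathcal B)\sup_{G\in\mathcal B}\II_\theta(v_G;\mathcal A)
\]
for all $\mathcal A$ and $\theta$.
\end{lemma}\begin{proof}
Let $\omega$ be a cell with gradient $G\in\mathcal B$, and let $\Pi$ be the domain of $v_G$. A Whitney decomposition in coordinates adapted to $\Pi$ divides $\omega$, up to a null set, into rhombi $x_k+r_k\Pi$ on which $\dist(\cdot,\partial\omega)$ is comparable to $r_k$. On each of them put
\[
\tilde y(x):=y(x)+r_kv_G\Big(\frac{x-x_k}{r_k}\Big)-G(x-x_k).
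\]
The corrections are uniformly Lipschitz and vanish on the boundaries of the disjoint rhombi, so $\tilde y$ is Lipschitz. Each rhombus contributes $r_k^{2-\theta}\II_\theta(v_G;\mathcal A)$, and $\sum_kr_k^{2-\theta}\le C\int_\omega\varrho_y^{-\theta}\,dx$.
\end{proof}

We next recall the twelve-triangle element of Powell and Sabin \cite{PS}, see also \cite[Chapter 6]{LS}. Divide a triangle by its medians and by the segments joining the midpoints of its sides. There is exactly one $C^1$ function, quadratic on each of the twelve parts, with prescribed values and gradients at the vertices and prescribed normal derivatives at the midpoints. On a conforming triangulation these interpolants join to a $C^1$ function.

\begin{lemma}[Interpolation]\label{interp}
Let $O\subset\R^2$ be bounded and open, and let $d_O:=\dist(\cdot,\partial O)$. Let $S\in C^3(O)$ satisfy $d_O|\nabla^3S|\le\xi$. There is $\hat S\in C^1(O)$, quadratic on each triangle $T$ of a locally finite triangulation of $O$, such that
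\begin{gather*}
|\nabla^k(\hat S-S)|\le C\xi\,d_O^{2-k}\quad(k=0,1,2),\\
\sum_T\int_T\dist(q,\partial T)^{-\theta}\,dq\le C_\theta\int_Od_O^{-\theta}\,dq .
\end{gather*}
In particular, the extension of $\hat S-S$ by zero belongs to $C^{1,1}(\R^2)$.
\end{lemma}

\begin{proof}
Decompose $O$ into dyadic Whitney squares. Join the center of each square to all vertices of Whitney squares on its boundary. This gives a conforming triangulation with finitely many shapes up to translations and dilations. Let $\hat S$ be the Powell--Sabin interpolant of $S$.

On a triangle of diameter $r$ we have $d_O\simeq r$. The interpolation reproduces quadratic polynomials, so Taylor's formula and scaling give $|\nabla^k(\hat S-S)|\le Cr^{3-k}\xi/r$. The twelve parts of this triangle contribute at most $C_\theta r^{2-\theta}$ to the sum, which proves the second estimate.
\end{proof}

\section{Exit directions}\label{sec:exit}

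The matrices of $\SL$ that can meet $F$ across an interface with normal $n$ are $F(\Id+tZ(n))$, $t\in\R$. We look for normals along which this line enters $\UU$. The normal is allowed to vary affinely along a shear segment.

\begin{definition}[Exit]
Let $(F_\alpha)_{\alpha\in I}$ be a shear segment with normal $\nu$ and $N(F_\alpha)\le1$ for all $\alpha\in I$. Given $\lambda\in\R$, write
\[
n^\alpha:=(\Id+\lambda\alpha Z(\nu))^Tn=n+\lambda\alpha\,(J\nu\cdot n)\,\nu .
\]
A vector $n\ne0$ is a \emph{$\lambda$-exit} of the segment if for every $\alpha\in I$ there is $t>0$ with $N\big(F_\alpha(\Id-tZ(n^\alpha))\big)<1$.
\end{definition}

\begin{lemma}[Stability]\label{stability}
If $n$ is a $\lambda$-exit, so is every nonzero multiple of $n$. Moreover, there is $\gamma>0$ such that
\[
N\big(F_\alpha(\Id-tZ(\tilde n^\alpha))\big)\le1-\gamma t\qquad\text{for }\alpha\in I,\ 0\le t\le\gamma,\ |\tilde n-n|\le\gamma .
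\]
\end{lemma}

\begin{proof}
The first claim follows from $Z(rn)=r^2Z(n)$. For the second, fix $\alpha_0\in I$. By continuity there are $t_0,\gamma_0>0$ such that the left-hand side is at most $1-\gamma_0t_0$ for $t=t_0$ and all $(\alpha,\tilde n)$ near $(\alpha_0,n)$. It is convex in $t$ and at most $1$ for $t=0$. Hence it is at most $1-\gamma_0t$ on $[0,t_0]$. We conclude by compactness of $I$.
\end{proof}

We now connect each well, through the interior of the hull, to a twin. This is a habit plane in the sense of \cite{BJ}, with a pure variant in the role of the austenite.

\begin{proposition}[Two segments]\label{segments}
For every $U\in K$ there are a shear segment $(G_\alpha)_{\alpha\in[0,a]}$ with normal $\nu$ and $a>0$, a shear segment $(H_\beta)_{\beta\in[\beta_-,\beta_+]}$ with $\beta_-<0<\beta_+$, numbers $\lambda,\lambda'$, and linearly independent vectors $n_1,n_2$, such that
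\begin{itemize}
\item[i)] $G_0=U$, $G_a=H_0$, $H_{\beta_\pm}\in K$, and $G_\alpha\in\UU$ for $0<\alpha<a$;
\item[ii)] $n_1$ and $n_2$ are $\lambda$-exits of $(G_\alpha)$;
\item[iii)] $\nu$, $n_1^a$, and $n_2^a$ are $\lambda'$-exits of $(H_\beta)$, where $n_j^a$ is computed with $\lambda$ and $\nu$.
\end{itemize}
\end{proposition}

\begin{proof}
\textbf{Step 1.} We reduce to a normal form. For $M\in\SL$ we have $Z(M^Tn)=M^{-1}Z(n)M$ and $N_{KM}(FM)=N_K(F)$. The statement is therefore invariant under $K\mapsto KM$, $F\mapsto FM$, $n\mapsto M^Tn$. It is also invariant under rotations acting on the left.

Pick $V\in K$ in a well different from that of $U$. The matrices $U^TU$ and $V^TV$ are distinct, positive definite, and of equal determinant. Their difference is thus an indefinite quadratic form and vanishes in two independent directions. After a suitable choice of $M$,
\[
|Ue_1|=|Ue_2|=|Ve_1|=|Ve_2|=:r .
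\]
The numbers $Ue_1\cdot Ue_2$ and $Ve_1\cdot Ve_2$ are distinct and both have square $r^4-1$. Replacing $(e_1,e_2)$ by $(e_2,-e_1)$ if necessary, we assume that the first is positive. Up to rotations, $U=T_1$ and $V=T_{-1}$, where
\[
T_\mu:=r\begin{pmatrix}1&\kappa\mu\\0&d\end{pmatrix},\qquad 0<\kappa<1,\quad d=\sqrt{1-\kappa^2}=r^{-2}.
\]
For $F\in\SL$ and $0<\tau\le1$ we have
\begin{equation}\label{columns}
|Fe_1|\le\tau r,\quad|Fe_2|\le\tau r\quad\Longrightarrow\quad N(F)\le\tau .
\end{equation}
Indeed, $(Fe_1\cdot Fe_2)^2\le\tau^4r^4-1\le\tau^4r^4\kappa^2$, so that
\[
|F\xi|^2\le\tau^2r^2(\xi_1^2+\xi_2^2+2\kappa|\xi_1\xi_2|)=\tau^2\max\{|U\xi|^2,|V\xi|^2\}.
\]

\textbf{Step 2.} Let $n=(1,z)$ and $F=T_\mu(\Id+tZ(n))$. Then $F=T_\mu+rt\,b\otimes n$ with $b=(z-\kappa\mu,-d)$. Hence
\begin{align}
r^{-2}|Fe_1|^2&=1+2t(z-\kappa\mu)+t^2|b|^2&&\text{for all }\mu\in\R,\label{first}\\
r^{-2}|Fe_2|^2&=1+2tz(\kappa\mu z-1)+t^2z^2|b|^2&&\text{for }\mu=\pm1.\notag
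\end{align}
Also, $|T_\mu e_2|<r$ for $|\mu|<1$. By \eqref{columns}, $N(F)<1$ for all small $t<0$ in each of the three cases
\begin{equation}\label{cases}
\mu=1,\ z>1/\kappa;\qquad \mu=-1,\ -\kappa<z<0;\qquad|\mu|<1,\ z>\kappa\mu .
\end{equation}

\textbf{Step 3.} Set $z_0:=\kappa^3/2$, $\nu:=(1,z_0)$, and $G_\alpha:=T_1(\Id+\alpha Z(\nu))$. By \eqref{first}, the convex parabola $\alpha\mapsto r^{-2}|G_\alpha e_1|^2$ has value $1$ and slope $2(z_0-\kappa)<0$ at $\alpha=0$. It returns to the value $1$ at some $a>0$, with the opposite slope. Since $\det G_a=1$, we have $G_a=RT_{\mu_*}$ for a rotation $R$ and some $\mu_*\in\R$. Applying \eqref{first} at $\mu_*$ and comparing slopes gives $z_0-\kappa\mu_*=\kappa-z_0$, that is,
\[
\mu_*=\kappa^2-1\in(-1,0).
\]
In particular $|G_ae_2|<r$. By convexity, both columns of $G_\alpha$ are shorter than $r$ for $0<\alpha<a$. Thus i) holds with
\[
H_\beta:=G_a(\Id+\beta Z(e_2))=RT_\mu,\qquad\beta=\kappa(\mu-\mu_*),\quad\mu\in[-1,1].
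\]

Choose $\lambda':=\kappa^{-2}$. Along $(H_\beta)$ we then have $\nu^\beta=(1,z(\mu))$, where $z(\mu)=z_0+(\mu-\mu_*)/\kappa$. At the endpoints,
\[
z(-1)=\frac{\kappa^3}2-\kappa\in(-\kappa,0),\qquad z(1)=\frac{\kappa^3}2+\frac{2-\kappa^2}\kappa>\frac1\kappa .
\]
The affine function $z(\mu)-\kappa\mu$ is positive at $\pm1$, hence on $[-1,1]$. By \eqref{cases}, $\nu$ is a $\lambda'$-exit of $(H_\beta)$.

\textbf{Step 4.} Let $n_j:=(1,z_j)$ with $z_2>z_1>1/\kappa$. These vectors are not parallel to $\nu$. As $\lambda\to\infty$, the line spanned by $n_j^a=n_j+\lambda a(J\nu\cdot n_j)\nu$ therefore tends to $\R\nu$. For large $\lambda$, Lemma~\ref{stability} gives iii).

It remains to check the exit condition for $n_j$ along $(G_\alpha)$. At $\alpha=0$ it is the first case of \eqref{cases}. For $0<\alpha<a$ it holds because $N(G_\alpha)<1$. At $\alpha=a$ it is the condition in iii) at $\beta=0$.
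\end{proof}

\section{Transition layers}\label{sec:layer}

For an open convex set $P$ and $\delta>0$, write
\[
P^{\delta}:=\{x:\dist(x,P)<\delta\},\qquad P^{-\delta}:=\{x:\dist(x,\R^2\setminus P)>\delta\}.
\]
The next proposition inserts an exact laminate into a polygon, up to a layer of thickness of order $\delta$. The distance of the gradients in the layer from the boundary of the hull does not deteriorate as $\delta\to0$.

\begin{proposition}[Thin layer]\label{layer}
For each $\gamma\in(0,1)$ there are constants $c,C,C_\theta$, which may depend on $\gamma$, with the following property. Let $\eta,\delta\in(0,1)$ and $|\lambda|\le1/\gamma$. Let $F_\alpha=F(\Id+\alpha Z(\nu))$, $\alpha\in I$, be a shear segment with $|\nu|=1$. Let
\[
P=\{\ell_1<0,\dots,\ell_l<0\},\qquad l\le6,
\]
be a nonempty polygon of diameter at most $1$, where $\ell_j$ is affine with unit gradient $n_j$. Assume that
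\begin{equation}\label{hyp}
N\big(F_\alpha(\Id-tZ(n_j^\alpha))\big)\le1-\gamma t\qquad\text{for }\alpha\in I,\ 1\le j\le l,\ 0\le t\le\gamma\eta .
\end{equation}
Put $h:=c\eta\delta$. Let $\sigma:\R\to I$ be an $h$-periodic step function with mean zero and at most four steps per period.

Then there are a piecewise affine, area-preserving, $C$-bi-Lipschitz homeomorphism $\Psi$ of $\R^2$ and an open set $D$, with $|\Psi-{\rm id}|\le\delta$ and $P^{-4\delta}\subset D\subset P^{-2\delta}$, such that:
\begin{itemize}
\item[i)] $\Psi={\rm id}$ on the exterior of $P^{2\delta}$, which is a single cell.
\item[ii)] In $D$ we have $\nabla\Psi(x)=\Id+\sigma(\nu\cdot x)Z(\nu)$. The cells in $D$ are its intersections with the strips given by the steps of $\sigma$. Such a cell on which $\sigma=\alpha$ is an intersection of half-planes with normals $\pm\nu,n_1^\alpha,\dots,n_l^\alpha$.
\item[iii)] For a.e.\ $x\notin D$: if $\Psi(x)\in P$, then $F\nabla\Psi(x)\in\UU_{c\eta}$; if $\Psi(x)\notin P$, then $G\nabla\Psi(x)\in\UU_{c\eta}$ for all $G\in\UU_\eta$.
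\item[iv)] For every $\theta\in(0,1)$,
\[
\int_D\varrho_\Psi^{-\theta}\,dx\le\frac{C_\theta}{\eta\delta},\qquad\int_{P^{3\delta}\setminus D}\varrho_\Psi^{-\theta}\,dx\le C_\theta\frac{\delta^{1-\theta}}\eta .
\]
\end{itemize}
\end{proposition}

\begin{proof}
Rotate the coordinates so that $\nu=e_2$, and write $E:=e_1\otimes e_2$. By \eqref{hyp} with $t=0$, the matrices $F_\alpha$ and the interval $I$ are bounded in terms of $K$. We set $t:=c_1\eta$. The constant $c_1$ will be chosen small, and then $c$ small compared with $c_1$. The constants in Steps 1--4 do not depend on these choices.

\textbf{Step 1.} For a function $S$ of $q\in\R^2$, with partial derivatives $S_i$ and $S_{ij}$, define
\begin{equation}\label{XY}
\begin{aligned}
X(q)&:=\big(q_1-\lambda S_2,\ q_2+(1-\lambda)S_1\big),\\
Y(q)&:=\big(q_1+(1-\lambda)S_2,\ q_2-\lambda S_1\big).
\end{aligned}
\end{equation}
We shall take $\Psi=Y\circ X^{-1}$. Note that $q_1=(1-\lambda)X_1+\lambda Y_1$ and $q_2=\lambda X_2+(1-\lambda)Y_2$. These are the mixed coordinates of the introduction. We have
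\begin{align*}
\nabla X&=\begin{pmatrix}1-\lambda S_{12}&-\lambda S_{22}\\(1-\lambda)S_{11}&1+(1-\lambda)S_{12}\end{pmatrix},\\
\nabla Y&=\begin{pmatrix}1+(1-\lambda)S_{12}&(1-\lambda)S_{22}\\-\lambda S_{11}&1-\lambda S_{12}\end{pmatrix}.
\end{align*}
These matrices have the same determinant. Where it is nonzero,
\[
\GG(\nabla^2S):=\nabla Y(\nabla X)^{-1}
\]
is a smooth function of the Hessian with values in $\SL$.

At the Hessian $\alpha\,e_2\otimes e_2$ we get $\nabla X=\Id-\lambda\alpha E$ and $\GG=\Id+\alpha E$. Vary the Hessian in a direction $n\otimes n$, with $n=(u,w)$. The variations of $\nabla X$ and $\nabla Y$ are $f\otimes n$ and $g\otimes n$, where
\[
f=(-\lambda w,(1-\lambda)u),\qquad g=((1-\lambda)w,-\lambda u).
\]
The variation $\dot\GG$ of $\GG$ therefore satisfies
\begin{align*}
\GG^{-1}\dot\GG&=\big((\Id-\alpha E)g-f\big)\otimes(\Id+\lambda\alpha E)^Tn\\
&=(w+\lambda\alpha u,-u)\otimes(u,w+\lambda\alpha u)=Z(n^\alpha).
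\end{align*}
Let $\alpha\in I$ and $\Lambda\subset\{1,\dots,l\}$, and let $B$ be a small symmetric matrix. Taylor's formula yields
\begin{multline}\label{taylor}
\GG\Big(\alpha\,e_2\otimes e_2-t\sum_{j\in\Lambda}n_j\otimes n_j+B\Big)\\
=(\Id+\alpha E)\Big(\Id-t\sum_{j\in\Lambda}Z(n_j^\alpha)\Big)+O(t^2+|B|).
\end{multline}

\textbf{Step 2.} Let $\Sigma$ be an $h$-periodic function with $\Sigma''=\sigma$, $|\Sigma'|\le Ch$, and $|\Sigma|\le Ch^2$. Choose smooth $\zeta,\tilde\zeta:\R^2\to[0,1]$ whose derivatives of order $k\le3$ are bounded by $C\delta^{-k}$, with
\[
\zeta=1\text{ on }P^{-2\delta},\quad\zeta=0\text{ off }P^{-\delta},\qquad\tilde\zeta=1\text{ on }P^{\delta},\quad\tilde\zeta=0\text{ off }P^{2\delta}.
\]
Set
\[
S^0(q):=\zeta(q)\Sigma(q_2)-\frac t2\,\tilde\zeta(q)\sum_{j=1}^l\big(\ell_j(q)+3\delta\big)_+^2 .
\]

Let $O$ be the open set obtained from $P^{2\delta}\setminus P^{-3\delta}$ by removing the lines $\{\ell_j=-3\delta\}$ and the horizontal lines through the endpoints of the steps of $\sigma$. On $O$ the function $S^0$ is smooth, $|\nabla^3S^0|\le C/\delta$, and $d_O\le h$. Apply Lemma~\ref{interp} with $\xi=Ch/\delta=Cc\eta$. Let $S\in C^{1,1}(\R^2)$ be equal to the interpolant in $O$ and to $S^0$ elsewhere.

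The function $S$ is piecewise quadratic. It equals $\Sigma(q_2)$ on $P^{-3\delta}$ and vanishes outside $P^{2\delta}$. Since $\ell_j\le2\delta$ on $P^{2\delta}$ and $c\eta\le t$, we have
\begin{equation}\label{rough}
|\nabla S|\le Ct\delta,\qquad|\nabla^2S-\zeta\sigma\,e_2\otimes e_2|\le Ct\qquad\text{a.e. in }\R^2 .
\end{equation}
More precisely, with $\Lambda(q):=\{j:\ell_j(q)>-3\delta\}$,
\begin{equation}\label{fine}
\nabla^2S=\zeta\sigma\,e_2\otimes e_2-t\sum_{j\in\Lambda(q)}n_j\otimes n_j+O(c\eta)\qquad\text{a.e. in }P^{\delta}.
\end{equation}

\textbf{Step 3.} Define $X,Y$ by \eqref{XY}. By \eqref{rough}, their gradients lie in the closed convex set
\[
\{\Id+\beta E+B:\ |\beta|\le C,\ |B|\le Ct\}.
\]
For small $c_1$, the matrices in this set have uniformly bounded inverses. By convexity, $X(q)-X(q')$ is the image of $q-q'$ under one of them, and the same holds for $Y$. So $X$ and $Y$ are $C$-bi-Lipschitz. Their images are open and closed, hence equal to $\R^2$. Both maps are the identity outside $P^{2\delta}$, and for small $c_1$ they move points by at most $\delta/2$.

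Put $\Psi:=Y\circ X^{-1}$ and $D:=X(P^{-3\delta})$. Then $\det\nabla\Psi=1$, $|\Psi-{\rm id}|\le\delta$, and $D$ satisfies the stated inclusions. As cells we take the images under $X$ of the triangles in $O$, of the intersections of $P^{-3\delta}$ with the strips, and of the exterior of $P^{2\delta}$. This gives i).

On $P^{-3\delta}$ we have $X(q)=(q_1-\lambda\Sigma'(q_2),q_2)$. Thus $X$ preserves each strip there, and $\Psi(x)=x+\Sigma'(x_2)e_1$ in $D$. Where $\sigma=\alpha$, the map $X$ is affine and acts on normals by $(\nabla X)^{-T}n=n^\alpha$. This proves ii).

\textbf{Step 4.} Let $x=X(q)\notin D$, outside a null set. Then $\Lambda:=\Lambda(q)$ is nonempty.

If $\Psi(x)=Y(q)\in P$, then $q\in P^\delta$ and \eqref{fine} applies. Moreover $\alpha:=\zeta(q)\sigma(q_2)\in I$, because $0\in I$. The matrix $\Id-t\sum_{j\in\Lambda}Z(n_j^\alpha)$ is the average of the matrices $\Id-(\#\Lambda)\,tZ(n_j^\alpha)$, $j\in\Lambda$. Assume $6c_1\le\gamma$. By \eqref{taylor}, \eqref{hyp}, and the convexity of $N$,
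\[
N(F\nabla\Psi(x))\le1-\gamma t+Ct^2+Cc\eta\le1-c\eta,
\]
provided first $c_1$ and then $c$ are small enough.

If $Y(q)\notin P$, then $q\notin P^{-\delta}$ and $\zeta(q)=0$. By \eqref{rough}, $|\nabla\Psi(x)-\Id|\le Ct$. Hence $N(G\nabla\Psi(x))\le1-\eta+Ct\le1-\eta/2$ for $G\in\UU_\eta$. This proves iii).

\textbf{Step 5.} The constants $c_1$ and $c$ are now fixed. There are at most $C/h$ cells in $D$, all convex, so \eqref{cake} gives the first bound in iv).

The set $O$ lies within distance $3\delta$ of $\partial P$ and is covered by $C/\delta$ discs of radius $\delta$. In each doubled disc, $\partial O$ is contained in the union of $C/\eta$ lines and the convex curve $\partial P^{2\delta}$. It follows that
\[
|\{q\in O:d_O(q)<r\}|\le C\eta^{-1}\min\{r,\delta\}.
\]
By \eqref{cake}, Lemma~\ref{interp}, and the bi-Lipschitz bound on $X$, the integral of $\varrho_\Psi^{-\theta}$ over $P^{2\delta}\setminus D$ is at most $C_\theta\delta^{1-\theta}/\eta$. On $P^{3\delta}\setminus P^{2\delta}$ we apply \eqref{cake} directly.
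\end{proof}

We record how this produces models. Suppose that \eqref{hyp} holds for the normals of a rhombus $\Pi$ of diameter $1$, that $F\in\UU_\eta$, and that $\delta$ is small. Apply Proposition~\ref{layer} to $P=\Pi^{-3\delta}$. Then $w:=F\Psi|_\Pi$ is a model for $F$, with
\begin{equation}\label{model}
\begin{gathered}
\nabla w=F_{\sigma(\nu\cdot x)}\ \text{ in }D,\qquad\nabla w\in\UU_{c\eta}\ \text{ a.e. in }\Pi\setminus D,\\
\II_\theta(w)\le\frac{C_\theta}{\eta\delta},\qquad\int_{\Pi\setminus D}\varrho_w^{-\theta}\,dx\le C_\theta\frac{\delta^{1-\theta}}\eta .
\end{gathered}
\end{equation}
The outer cell $\Pi\setminus\overline{P^{2\delta}}$ has area at most $C\delta$ and is bounded by two convex curves, so it is covered by \eqref{cake}.

\section{Reduction of the unfinished region}\label{sec:gen}

For each $U_i$ fix the data of Proposition~\ref{segments}, with unit lamination normals, and denote the first segment by $(G^i_\alpha)$. In this section $0<\eta\le\eta_0$, where $\eta_0$ is small in terms of $K$. Following the idea of in-approximation \cite{MS}, we introduce the inner wells
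\[
K_\eta:=\bigcup_{i=1}^m\SO\,G^i_{c_0\eta}.
\]
Here $c_0>0$ is so small that $|G^i_{c_0\eta}e|\ge(1-\eta)|U_ie|$ for all $i$ and $e$. Then $N_{K_\eta}\le N/(1-\eta)$.

The function $\alpha\mapsto N(G^i_\alpha)$ is convex, at most $1$ at $\alpha=0$, and less than $1$ at the midpoint of the segment. Hence $N\le1-c\eta$ on $K_\eta$ and on its convex hull. Together with Lemma~\ref{lamination}, this gives
\begin{equation}\label{sandwich}
\UU_\eta\subset K_\eta^{(2)}\subset\UU_{c\eta}.
\end{equation}

\begin{lemma}[Interior splitting]\label{split}
Let $j\in\{1,2\}$, $F\in K_\eta^{(j)}$, and $0<\delta\le\eta$. There is a model $v$ for $F$ with $\nabla v\in\UU_{c\eta}$ a.e.\ such that, for all $\theta\in(0,1)$,
\[
\II_\theta(v)\le\frac{C_\theta}{\eta\delta},\qquad\II_\theta\big(v;(K_\eta^{(j-1)})^c\big)\le C_\theta\frac{\delta^{1-\theta}}\eta .
\]
\end{lemma}

\begin{proof}
If $F\in K_\eta^{(j-1)}$, take $v=Fx$. Otherwise $F$ is an interior point of a shear segment with endpoints in $K_\eta^{(j-1)}$. By \eqref{sandwich}, this segment lies in $\UU_{\eta'}$ with $\eta'=c\eta$. For any unit vector $n$ we then have $N(F_\alpha(\Id-tZ(n)))\le1-\eta'+Ct$. So \eqref{hyp} holds with $\lambda=0$, with $\eta'$ in place of $\eta$, and with $\gamma$ depending only on $K$. Use \eqref{model} on a square, with $\sigma$ taking only the two endpoint values.
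\end{proof}

\begin{lemma}[Reaching the wells]\label{finish}
Let $F\in K_\eta$, $0<\delta\le\eta$, and $0<\delta'\le\eta^2\delta$. There is a model $v$ for $F$ with $\nabla v\in K\cup\UU_{c\eta}$ a.e.\ such that, for all $\theta\in(0,1)$,
\[
\II_\theta(v)\le\frac{C_\theta}{\eta^2\delta\delta'},\qquad\II_\theta(v;K^c)\le\frac{C_\theta}{\eta^2}\Big(\delta^{1-\theta}+\frac{(\delta')^{1-\theta}}\delta\Big).
\]
\end{lemma}

\begin{proof}
Up to a rotation, $F=G^i_{\bar\alpha}$ with $\bar\alpha=c_0\eta$. We drop the index $i$ and use the notation of Proposition~\ref{segments}.

\textbf{Step 1.} We first split $F$ into $U$ and $H_0$. Consider the segment $F_\alpha=G_{\bar\alpha+\alpha}$, $\alpha\in[-\bar\alpha,a-\bar\alpha]$. Let $\Pi$ be a rhombus of diameter $1$ with sides orthogonal to $n_1^{\bar\alpha}$ and $n_2^{\bar\alpha}$. The lengths of these two vectors and the angles of $\Pi$ are bounded above and below independently of $\eta$. Since $(n^{\bar\alpha})^\alpha=n^{\bar\alpha+\alpha}$, Proposition~\ref{segments}~ii) and Lemma~\ref{stability} give \eqref{hyp} with a constant $\gamma$ that depends only on $K$. Also $F\in\UU_{c\eta}$ by \eqref{sandwich}.

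We can thus use \eqref{model} with $c\eta$ in place of $\eta$. The period $h$ is a fixed multiple of $\eta\delta$, so $h':=h-12\delta'>0$ if $\eta_0$ is small. Let $\sigma$ take the values
\[
-\bar\alpha,\qquad0,\qquad a-\bar\alpha,\qquad0
\]
on consecutive intervals of lengths $(1-\bar\alpha/a)h'$, $6\delta'$, $(\bar\alpha/a)h'$, $6\delta'$. Its mean is zero.

The resulting model $w$ has at most $C/(\eta\delta)$ cells in $D$. They are of three kinds: \emph{pure slabs} with gradient $U$, \emph{twin slabs} with gradient $H_0$, and \emph{gaps} with gradient $F$. Outside the slabs, $\nabla w\in\UU_{\eta'}$ a.e., with $\eta'=c\eta$. Distinct slabs are at distance at least $6\delta'$ from each other, and their $3\delta'$-neighborhoods lie in $\Pi$.

\textbf{Step 2.} Let $Q$ be a twin slab. By Proposition~\ref{layer}~ii), it is an intersection of six half-planes with normals parallel to $\nu$, $n_1^a$, $n_2^a$. These are $\lambda'$-exits of $(H_\beta)$. Apply Proposition~\ref{layer} to $Q$ and this segment, with parameters $\lambda',\eta',\delta'$ and a step function with values $\beta_\pm$. We obtain a map $\Psi_Q$ and a set $D_Q$.

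Let $\Psi$ be equal to $\Psi_Q$ on each $Q^{2\delta'}$ and to the identity elsewhere. The exterior of $\bigcup_QQ^{2\delta'}$ is one cell of $\Psi$. Define $v:=w\circ\Psi$ on $\Pi$.

Since $\Psi(D_Q)\subset Q$, we have $\nabla v\in\{H_{\beta_-},H_{\beta_+}\}\subset K$ on $D_Q$. The map $\Psi$ preserves $Q^{2\delta'}$, and $\nabla w\in\UU_{\eta'}$ on $Q^{2\delta'}\setminus Q$. By Proposition~\ref{layer}~iii), $\nabla v\in\UU_{c\eta}$ on $Q^{2\delta'}\setminus D_Q$. Elsewhere $v=w$. So $\nabla v\in K\cup\UU_{c\eta}$ a.e., and $v=Fx$ on $\partial\Pi$.

\textbf{Step 3.} As cells of $v$ we take the sets $\omega\cap\Psi^{-1}(\omega')$, where $\omega$ is a cell of $\Psi$ and $\omega'$ is a cell of $w$. Then
\[
\varrho_v\ge c\min\{\varrho_\Psi,\varrho_w\circ\Psi\}.
\]
On $Q^{3\delta'}$ we have $\varrho_\Psi=\varrho_{\Psi_Q}$. Outside all the sets $Q^{3\delta'}$ we have $\Psi={\rm id}$ and $\varrho_\Psi\ge\frac13\dist(\cdot,\bigcup Q)\ge\frac13\varrho_w$. As $\Psi$ preserves area, every measurable $A\subset\Pi$ satisfies
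\begin{equation}\label{comp}
\int_A\varrho_v^{-\theta}\,dx\le C\int_{\Psi(A)}\varrho_w^{-\theta}\,dx+C\sum_Q\int_{A\cap Q^{3\delta'}}\varrho_{\Psi_Q}^{-\theta}\,dx .
\end{equation}
With $A=\Pi$, the first claimed bound follows from \eqref{model} and Proposition~\ref{layer}~iv).

Now let $A=\{\nabla v\notin K\}$. Up to null sets, $A$ misses the pure slabs and the sets $D_Q$. The sum in \eqref{comp} is therefore at most $C_\theta(\delta')^{1-\theta}/(\eta^2\delta)$. Since $\Psi(D_Q)\supset Q^{-5\delta'}$, the set $\Psi(A)$ lies in the union of $\Pi\setminus D$, the gaps, and the sets $Q\setminus Q^{-5\delta'}$. The first of these contributes at most $C_\theta\delta^{1-\theta}/\eta$, by \eqref{model}. Each of the others is a subset of area at most $C\delta'$ of a convex cell of $w$, and contributes at most $C_\theta(\delta')^{1-\theta}$ by \eqref{cake}. There are at most $C/(\eta\delta)$ of them. This proves the second bound.
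\end{proof}

\begin{proposition}[One generation]\label{generation}
There are $c_*,\eta_0\in(0,1)$, depending only on $K$, such that the following holds. For $0<\eta\le\eta_0$, $L\ge2$, and $F\in\UU_\eta$, there is a model $v$ for $F$ with $\nabla v\in K\cup\UU_{c_*\eta}$ a.e.\ and, for every $\theta\in(0,1)$,
\begin{align}
\II_\theta(v)&\le C_\theta\,\eta^{-3L^4},\label{total}\\
\II_\theta(v;K^c)&\le C_\theta\,\eta\qquad\text{if }(1-\theta)L\ge7 .\label{rest}
\end{align}
\end{proposition}

\begin{proof}
Put $\delta_j:=\eta^{L^j}$ for $j=1,\dots,4$. Then $\delta_j\le\eta$ and $\delta_4\le\eta^2\delta_3$. By \eqref{sandwich}, $F\in K_\eta^{(2)}$.

Start from the model of Lemma~\ref{split} with $j=2$ and $\delta=\delta_1$. In its cells with gradient in $K_\eta^{(1)}$, substitute the models of the same lemma with $j=1$ and $\delta=\delta_2$. In the resulting cells with gradient in $K_\eta$, substitute the models of Lemma~\ref{finish} with $(\delta,\delta')=(\delta_3,\delta_4)$.

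We obtain a model $v$ with $\nabla v\in K\cup\UU_{c_*\eta}$. By Lemma~\ref{subst},
\[
\II_\theta(v)\le\frac{C_\theta}{\eta^4\delta_1\delta_2\delta_3\delta_4},\qquad\II_\theta(v;K^c)\le\frac{C_\theta}{\eta^4}\sum_{j=1}^4\frac{\delta_j^{1-\theta}}{\delta_1\cdots\delta_{j-1}} .
\]
Since $L\ge2$, we have $\delta_1\cdots\delta_j\ge\eta^{2L^j}$, which gives \eqref{total}. The $j$-th term of the sum is at most $\eta^{L^{j-1}((1-\theta)L-2)}$. This is at most $\eta^5$ if $(1-\theta)L\ge7$, which gives \eqref{rest}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

In the iteration, the small factors \eqref{rest} multiply from one generation to the next. The large factor \eqref{total} is paid only once for each finished cell.

\begin{proof}[Proof of Theorem~\ref{th1}]
\textbf{Step 1.} Choose $\eta_1\le\eta_0$ with $F\in\UU_{\eta_1}$, and put
\[
\eta_k:=c_*^{k-1}\eta_1,\qquad L_k:=2k^{1/5},\qquad k\ge1 .
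\]
Let $y_1(x):=Fx$, with $\Omega$ as its only cell. As $\Omega$ is Lipschitz, $\II_\theta(y_1)<\infty$ for every $\theta<1$.

Suppose that $y_k$ is piecewise affine with $\nabla y_k\in K\cup\UU_{\eta_k}$. Apply Lemma~\ref{subst} with $\mathcal B=\UU_{\eta_k}\setminus K$ and the models of Proposition~\ref{generation} for $(\eta_k,L_k)$. This defines $y_{k+1}$. It has the same boundary values, and $\nabla y_{k+1}\in K\cup\UU_{\eta_{k+1}}$. Cells with gradient in $K$ are never changed. The sequence does not depend on $\theta$.

Fix $\theta\in(0,1)$ and let $b_k:=\II_\theta(y_k;K^c)$. By \eqref{total}, all $b_k$ are finite and
\begin{equation}\label{increment}
\II_\theta(y_{k+1};K)\le\II_\theta(y_k;K)+C_\theta\,\eta_k^{-3L_k^4}\,b_k .
\end{equation}
For large $k$ we have $(1-\theta)L_k\ge7$, and \eqref{rest} gives $b_{k+1}\le C_\theta\eta_kb_k$. Therefore
\[
b_k\le\exp\big(-\tfrac12|\log c_*|\,k^2+O(k)\big),\qquad\text{while}\qquad\eta_k^{-3L_k^4}=\exp\big(O(k^{9/5})\big).
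\]
The increments in \eqref{increment} are summable, so $\sup_k\II_\theta(y_k;K)<\infty$.

We also have $|\{\nabla y_k\notin K\}|\le(\operatorname{diam}\Omega)^\theta b_k\to0$. The maps $y_k-Fx$, extended by zero, are uniformly Lipschitz, and at almost every point the sequence is eventually constant. So $y_k$ converges uniformly to a Lipschitz solution $y$ of \eqref{problem}. This solution is piecewise affine, its cells being all the cells of the $y_k$ with gradient in $K$. By monotone convergence, $\II_\theta(y)<\infty$.

Since $\nabla y$ is bounded, and constant on the disc with center $x$ and radius $\varrho_y(x)$, we get for $sp<1$
\[
\int_\Omega\int_\Omega\frac{|\nabla y(x)-\nabla y(x')|^p}{|x-x'|^{2+sp}}\,dx'\,dx\le C_{s,p}\int_\Omega\varrho_y^{-sp}\,dx<\infty .
\]

\textbf{Step 2.} To prove i), let $y$ solve \eqref{problem} with $\nabla y\in W^{s,p}$ and $sp\ge1$. The wells are at positive distance from each other, so the indicator function $\chi$ of each phase satisfies
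\[
\int_\Omega\int_\Omega\frac{|\chi(x)-\chi(x')|}{|x-x'|^3}\,dx'\,dx<\infty .
\]
On a connected open subset of $\R^2$, a function with this property is constant \cite{Br}. Hence $\nabla y$ lies in a single well. By Liouville's theorem $y$ is affine, and so $F\in K$.

\textbf{Step 3.} To prove ii), let $m=2$. Each of $U_1,U_2$ is the more stretching one in some direction, so $N=1$ on $K$ and $F\notin K$. Suppose that a solution $y$ is locally a laminate. It is not affine, so there is $x_0\in\Omega$ in no neighborhood of which it is affine.

Let $e$ be the direction of the layers near $x_0$. There $\partial_ey$ is constant. The two values of $\nabla y$ lie in different wells, because a single well contains no rank-one connection. Thus $|\partial_ey|=|U_1e|=|U_2e|$.

Let $\Gamma$ be the component of $(x_0+\R e)\cap\Omega$ that contains $x_0$. Consider the points of $\Gamma$ near which $y$ is a laminate with layers parallel to $e$, but in no neighborhood of which it is affine. This set is open in $\Gamma$, by translation invariance along $e$. It is closed in $\Gamma$, because a nonconstant gradient cannot be invariant in two directions. So it is all of $\Gamma$, and $\partial_ey$ is constant along $\Gamma$. The endpoints of $\Gamma$ lie on $\partial\Omega$, whence $|Fe|=|U_1e|=|U_2e|$. This contradicts $N(F)<1$.

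Finally, by \cite{DM}, a Lipschitz map with gradient in two wells and with phases of locally finite perimeter is locally a laminate. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Constants may now depend on $\Omega$ and $F$. Let $y$ be the solution of Theorem~\ref{th1}, and extend $u:=y-Fx$ by zero. Let $\rho_\eps$ be a radial mollifier at scale $\eps$. Let $\varphi_\eps$ be a smooth cut-off that vanishes within distance $\eps$ of $\partial\Omega$, equals $1$ at distance more than $2\eps$, and satisfies $|\nabla^k\varphi_\eps|\le C\eps^{-k}$ for $k\le2$. Put
\[
y_\eps:=Fx+\varphi_\eps\,(u*\rho_\eps).
\]
Since $|u|\le C\dist(\cdot,\partial\Omega)$, we have $|\nabla y_\eps|\le C$ and $|\nabla^2y_\eps|\le C/\eps$. On the open set $\{\varrho_y>2\eps\}$ we have $y_\eps=y$, and the energy density vanishes there. By Chebyshev's inequality,
\[
\FF_\eps(y_\eps)\le C\,|\{\varrho_y\le2\eps\}|\le C\,\II_\theta(y)\,\eps^\theta .
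\]

Conversely, the gradient of any competitor $v$ has mean $F$. The Poincar\'e inequality in $BV$ yields
\begin{align*}
|\Omega|\dist(F,K)&\le\int_\Omega\dist(\nabla v,K)\,dx+\int_\Omega|\nabla v-F|\,dx\\
&\le C\FF_\eps(v)^{1/2}+C\eps^{-1}\FF_\eps(v).
\end{align*}
As $F\notin K$ and $\eps<1$, this forces $\FF_\eps(v)\ge c\,\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BJ} Ball, J.M., James, R.D.: Fine phase mixtures as minimizers of energy. {\it Arch. Ration. Mech. Anal.} {\bf 100} (1987), 13--52.

\bibitem{Bh} Bhattacharya, K.: {\it Microstructure of Martensite}. Oxford University Press, 2003.

\bibitem{BD} Bhattacharya, K., Dolzmann, G.: Relaxation of some multi-well problems. {\it Proc. Roy. Soc. Edinburgh Sect. A} {\bf 131} (2001), 279--320.

\bibitem{Br} Brezis, H.: How to recognize constant functions. Connections with Sobolev spaces. {\it Russian Math. Surveys} {\bf 57} (2002), 693--708.

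\bibitem{CC} Chan, A., Conti, S.: Energy scaling and branched microstructures in a model for shape-memory alloys with ${\rm SO}(2)$ invariance. {\it Math. Models Methods Appl. Sci.} {\bf 25} (2015), 1091--1124.

\bibitem{CKZ} Conti, S., Klar, M., Zwicknagl, B.: Piecewise affine stress-free martensitic inclusions in planar nonlinear elasticity. {\it Proc. R. Soc. A} {\bf 473} (2017), 20170235.

\bibitem{CM} Conti, S., Misiats, O.: Scaling laws for linear-elastic two-variant martensitic phase transitions in general domains. Preprint arXiv:2611.04329 (2026).

\bibitem{CT} Conti, S., Theil, F.: Single-slip elastoplastic microstructures. {\it Arch. Ration. Mech. Anal.} {\bf 178} (2005), 125--148.

\bibitem{DaM} Dacorogna, B., Marcellini, P.: General existence theorems for Hamilton--Jacobi equations in the scalar and vectorial cases. {\it Acta Math.} {\bf 178} (1997), 1--37.

\bibitem{DPR} Della Porta, F., R\"uland, A.: Convex integration solutions for the geometrically nonlinear two-well problem with higher Sobolev regularity. {\it Math. Models Methods Appl. Sci.} {\bf 30} (2020), 611--651.

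\bibitem{DM} Dolzmann, G., M\"uller, S.: Microstructures with finite surface energy: the two-well problem. {\it Arch. Ration. Mech. Anal.} {\bf 132} (1995), 101--141.

\bibitem{GKMS} Grandi, D., Kru\v z\'ik, M., Mainini, E., Stefanelli, U.: Equilibrium for multiphase solids with Eulerian interfaces. {\it J. Elast.} {\bf 142} (2020), 409--431.

\bibitem{KM} Kohn, R.V., M\"uller, S.: Surface energy and microstructure in coherent phase transitions. {\it Comm. Pure Appl. Math.} {\bf 47} (1994), 405--435.

\bibitem{LS} Lai, M.-J., Schumaker, L.L.: {\it Spline Functions on Triangulations}. Cambridge University Press, 2007.

\bibitem{MS} M\"uller, S., \v Sver\'ak, V.: Convex integration with constraints and applications to phase transitions and partial differential equations. {\it J. Eur. Math. Soc.} {\bf 1} (1999), 393--422.

\bibitem{PS} Powell, M.J.D., Sabin, M.A.: Piecewise quadratic approximations on triangles. {\it ACM Trans. Math. Software} {\bf 3} (1977), 316--325.

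\bibitem{RTZ} R\"uland, A., Taylor, J.M., Zillinger, C.: Convex integration arising in the modelling of shape-memory alloys: some remarks on rigidity, flexibility and some numerical implementations. {\it J. Nonlinear Sci.} {\bf 29} (2019), 2137--2184.

\bibitem{RZZ1} R\"uland, A., Zillinger, C., Zwicknagl, B.: Higher Sobolev regularity of convex integration solutions in elasticity: the planar geometrically linearized hexagonal-to-rhombic phase transformation. {\it J. Elast.} {\bf 138} (2020), 1--76.

\bibitem{RZZ2} R\"uland, A., Zillinger, C., Zwicknagl, B.: Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in ${\rm int}(K^{lc})$. {\it SIAM J. Math. Anal.} {\bf 50} (2018), 3791--3841.

\end{thebibliography}
\end{document}
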